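# Universal bounds for stable solutions of doubly nonlocal and polyharmonic problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable solutions of $(-\Delta)^s u=g(u)+(|x|^{-\mu}*F(u))f(u)$ satisfy an interior Hölder estimate whose constant does not depend on the nonlinearities. These need only be nonnegative and nondecreasing. No growth condition is imposed, every $\mu\in(0,N)$ is allowed, and $s$ is either in $(0,1)$ or a positive integer. The range of dimensions is optimal for $9/10<s<1$ and for every integer $s$. It is $N\le 9$ for the Laplacian and $N\le 12$ for the bilaplacian. For the other values of $s$ we obtain $N<10s$. As an application, extremal solutions in convex domains are bounded in the same dimensions.

**Key words:** Choquard equation, fractional Laplacian, polyharmonic operator, stable solutions, uniform bound, extremal solution.

*2020 Mathematics Subject Classification: 35B45, 35B65, 35B35, 35R11, 35J30.*

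## 1. Introduction

This paper concerns a priori bounds for the equation

$$
(P)\qquad (-\Delta)^s u=g(u)+\Big(\int_\Omega\frac{F(u(y))}{|x-y|^{\mu}}\,dy\Big)f(u)\quad\text{in }\Omega .
$$

Here $\Omega\subset\mathbb R^N$ is a bounded open set, $N\ge2$, $0<\mu<N$ and $F'=f$. The operator $(-\Delta)^s$ has symbol $|\xi|^{2s}$, with $s\in(0,1)$ or $s\in\mathbb N$.

The nonlocal term comes from the Choquard–Pekar equation [11]. Moroz and Van Schaftingen [12] adapted the Brezis–Kato method to it. For $0<s<1$ and all $\mu<N$, Giacomoni, Goel and Sreenadh [9] showed that energy solutions of the Dirichlet problem are bounded if $g$ and $f$ grow at most critically. They used this to study local minimizers of the energy. Their bound depends on the nonlinearities and on how the solution concentrates.

Local minimizers are stable, meaning that the second variation of the energy is nonnegative. This suggests asking whether stability can replace the growth conditions altogether. For $-\Delta u=g(u)$ this is a problem of Brezis [2]. Cabré, Figalli, Ros-Oton and Serra [3] solved it by proving a universal Hölder estimate for $N\le9$.

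For $0<s<1$ and $f=0$, the study of this question began with Ros-Oton and Serra [15]. Ros-Oton [13] identified the critical dimension for $g(u)=e^u$. Cabré and Sanz-Perela [4] treated $s=1/2$ and $N\le4$. Xiao [18] recently reached the optimal dimensions for all $s\in(0,1)$ and nonnegative convex $g$.

Less is known in higher order. For $\Delta^2u=\lambda g(u)$ with Navier conditions (see [1]) and general convex superlinear $g$, Cowan, Esposito and Ghoussoub [5] proved that the extremal solution is bounded if $N\le5$. For radial solutions Warnault [17] reached $N\le9$. The expected range $N\le12$ has been established for the exponential [6, 8]. To our knowledge, the optimal range for general $g$ was not known for any integer $s\ge2$, and no universal estimate was known in the presence of a Choquard term.

We settle both points by one argument. The first part of the paper proves the interior estimate and its optimality. The second part applies it to extremal solutions.

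**Remark 1.1.** For $s\le9/10$ we do not claim that our range $N<10s$ is optimal. When $f=0$ and $g$ is convex, [18] gives more. When $s=1$ and $f=0$, our estimate is contained in [3]. Decreasing terms, such as the singular one in [9], are not covered.

## 2. Functional framework and main results

Unless stated otherwise, $N>2s$. We put

$$
a=\frac N2-s,\qquad \sigma=\frac{N-\mu}2,\qquad D=x\cdot\nabla .
$$

For $|\kappa|<N/2$, let $\dot H^\kappa$ be the homogeneous Sobolev space with norm $\|w\|_\kappa=\||\xi|^\kappa\hat w\|_{L^2}$. For $0<\kappa<N/2$, the operator $I_\kappa=(-\Delta)^{-\kappa}$ is convolution with a positive multiple of $|x|^{2\kappa-N}$. Hence

$$
\|h_1\|_{-\kappa}\le\|h\|_{-\kappa},\qquad \int_{B_r}h\le Cr^{N/2-\kappa}\|h1_{B_r}\|_{-\kappa}\qquad\text{if }|h_1|\le h. \tag{2.1}
$$

The operator $(-\Delta)^\kappa$ is defined by duality on $L_\kappa=L^1(\mathbb R^N,(1+|x|)^{-N-2\kappa}dx)$. We use the following standard facts.

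- $C_c^\infty(\mathbb R^N\setminus\{0\})$ is dense in $\dot H^\kappa$.
- For $\varphi\in C_c^\infty$, multiplication by $\varphi(\cdot/r)$ is bounded on $\dot H^\kappa$, uniformly in $r$.
- If $(-\Delta)^sw=0$ in $B_2$, then $\|w\|_{C^j(B_1)}\le C_j\|w\|_{L_s}$ for all $j$.

After multiplying $F$ by a constant, $(P)$ reads

$$
(-\Delta)^su=\rho:=g(u)+Vf(u),\qquad V=I_\sigma\big(1_\Omega F(u)\big).
$$

Our only hypothesis on the nonlinearities is the following.

$(\mathcal M)$ The functions $g$, $F$ and $f=F'$ are $C^1$, nonnegative and nondecreasing on an interval containing $u(\Omega)$.

**Definition 2.1.** A *solution* of $(P)$ is a function $u\in L_s\cap C(\Omega)$ with $F(u)\in L^1(\Omega)$ that satisfies the equation in distributions. Put $W=g'(u)+Vf'(u)\ge0$. The solution is *stable* if

$$
\int_\Omega W\phi^2+\|f(u)\phi\|_{-\sigma}^2\le\|\phi\|_s^2\qquad\text{for all }\phi\in C_c^\infty(\Omega). \tag{2.2}
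$$

No boundary condition is imposed. If $u$ is locally $C^\alpha$ with $\alpha\le1$, then so are $V$ and $\rho$. A bootstrap therefore gives $u,V,\rho\in C^1(\Omega)$, $u\in H^{2s+1}_{\rm loc}(\Omega)$ and $V\in H^{2\sigma+1}_{\rm loc}(\Omega)$, with bounds that depend on the nonlinearities.

To state the condition on the dimension, let

$$
\mathcal R(s,\beta)=\frac{\Gamma(2\beta)\,\Gamma(\beta+s)^2}{\Gamma(1+s)\,\Gamma(\beta)^2\,\Gamma(2\beta+s)} .
$$

This is increasing in $\beta>0$, because $\Gamma'/\Gamma$ is concave. We assume

$$
(\mathcal D)\qquad N<10s\ \text{ if }0<s<1,\qquad\quad \mathcal R\Big(s,\frac{N-2s}4\Big)<1\ \text{ if }s\in\mathbb N .
$$

For $s=1,2,3$ this means $N\le9$, $N\le12$ and $N\le14$, respectively.

**Theorem 2.2.** *Assume $(\mathcal D)$ and $0<\mu<N$. There are $\gamma,C>0$, depending only on $N,s,\mu$, with the following property. If $(\mathcal M)$ holds and $u$ is a stable solution of $(P)$ in $\Omega\supset B_1$, then*

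$$
\|u\|_{C^\gamma(\overline B_{1/2})}\le C\|u\|_{L_s}.
$$

**Theorem 2.3.** *If $\mathcal R(s,\frac{N-2s}4)\ge1$, there is a sequence of stable solutions in $B_1$, with $F=0$ and $g=g_n$ satisfying $(\mathcal M)$, that is bounded in $L_s$ and unbounded in $L^\infty(B_{1/2})$.*

For $s\le1$ we have $\mathcal R(s,2)=\frac{6(1+s)}{(2+s)(3+s)}\ge1$, so Theorem 2.3 applies to all $N\ge10$. Thus $(\mathcal D)$ is optimal in the class $(\mathcal M)$ for $9/10<s<1$ and for all $s\in\mathbb N$.

**Remark 2.4.** Let $s\in\mathbb N$ and $F=0$. The equation is then local, so $\|u\|_{L_s}$ can be replaced by $\|u\|_{L^1(B_1)}$. The estimate also holds for $N\le2s$. Indeed, adding dummy variables preserves (2.2), and $(\mathcal D)$ holds in dimension $2s+1$.

For the application, let $\Omega$ be smooth and consider

$$
(P_\lambda)\qquad(-\Delta)^su=\lambda\big(g(u)+Vf(u)\big),\quad u\ge0\quad\text{in }\Omega .
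$$

If $s<1$ we require $u=0$ outside $\Omega$. If $s\in\mathbb N$ we impose the Navier conditions $u=\Delta u=\dots=\Delta^{s-1}u=0$ on $\partial\Omega$.

**Theorem 2.5.** *Assume $(\mathcal D)$, and let $\Omega$ be smooth, bounded and convex. Let $(\mathcal M)$ hold on $[0,\infty)$, with $g(0)+F(0)f(0)>0$. Suppose that, as $t\to\infty$, either $g(t)/t\to\infty$, or $f(t)\to\infty$ and $f(0)>0$. Then there is $\lambda^*\in(0,\infty)$ such that, for $\lambda>0$, problem $(P_\lambda)$ has a bounded solution if and only if $\lambda\le\lambda^*$. The minimal solutions $u_\lambda$ are uniformly bounded. In particular, the extremal solution $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is bounded.*

We outline the proof of Theorem 2.2. As in [3], we use the function $\eta\,Du$, where $\eta$ is close to a power of $|x|$. However, we do not insert it into (2.2). By monotonicity, (2.2) says that the linearized nonlinearity is a contraction from the energy space to its dual, which is a form of the Birman–Schwinger principle. Applied to the pair $(\eta Du,\eta DV)$, this leads to $\mathcal Q^s_\eta(u)+\mathcal Q^\sigma_\eta(V)\le0$, where

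$$
\mathcal Q^\kappa_\eta(w)=\|\eta D(-\Delta)^\kappa w\|_{-\kappa}^2-\|\eta Dw\|_\kappa^2 . \tag{2.3}
$$

The nonlinearities no longer appear. Using the Mellin transform, we show that these forms are coercive for suitable weights. This yields a Liouville theorem, and a blow-up argument in the manner of Simon [16] turns it into the estimate.

Section 3 contains preliminary lemmas. Section 4 proves coercivity and the Liouville theorem. Theorems 2.2 and 2.3 are proved in Section 5, and Theorem 2.5 in Section 6.

## 3. Preliminary results

**Lemma 3.1.** *Let $u$ be a stable solution. Let $\phi,\phi'\in\dot H^s$ have compact support in $\Omega$, and let $\psi,\psi'\in\dot H^\sigma$. Then*

$$
2\int\phi'\big(W\phi+f(u)\psi\big)+2\int\psi' f(u)\phi\le\|\phi\|_s^2+\|\psi\|_\sigma^2+\|\phi'\|_s^2+\|\psi'\|_\sigma^2 .
$$

*Proof.* For $X=(\phi,\psi)$ put $\mathcal B(X)=\int W\phi^2+2\int f(u)\phi\psi$ and $\|X\|^2=\|\phi\|_s^2+\|\psi\|_\sigma^2$. Since $W\ge0$, inequality (2.2), extended by density, gives

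$$
|\mathcal B(X)|\le\int W\phi^2+\|f(u)\phi\|_{-\sigma}^2+\|\psi\|_\sigma^2\le\|X\|^2 .
$$

The left side of the lemma equals $\frac12\big(\mathcal B(X+X')-\mathcal B(X-X')\big)$. The parallelogram law concludes the proof. ∎

**Lemma 3.2.** *Let $0<\gamma<\min\{2s,1\}$. Consider all $w$ with $\|w\|_{C^\gamma(B_4)}+\|w\|_{L_s}\le1$ and $\rho=(-\Delta)^sw\ge0$ in $B_4$. These functions satisfy $\rho(B_2)+\|1_{B_2}\rho\|_{-s}\le C$, and they form a relatively compact subset of $H^s(B_1)$.*

*Proof.* Let $x\in B_3$ and $r\le1/4$, and let $\varphi$ be a standard cutoff for $B_r(x)$. Then $|(-\Delta)^s\varphi(y)|\le Cr^N(r+|y-x|)^{-N-2s}$, so

$$
\rho(B_r(x))\le\int(w-w(x))(-\Delta)^s\varphi\le Cr^{N-2s+\gamma}.
$$

Put $P=I_s(1_{B_2}\rho)$. Truncating the kernel at radius $r$ changes $P$ by $O(r^\gamma)$. Hence these potentials are uniformly bounded and equicontinuous. Moreover $\|P\|_s^2=\int_{B_2}P\,d\rho\le C$, and any two of them satisfy $\|P_1-P_2\|_s^2\le C\sup_{B_2}|P_1-P_2|$. So they are relatively compact in $\dot H^s$. Finally, $w-P$ is $s$-harmonic in $B_2$ and bounded in $L_s$, hence bounded in every $C^j(B_1)$. ∎

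Each term in (2.3) involves $\kappa+1$ derivatives of $w$, but their difference involves only $\kappa$.

**Lemma 3.3.** *Let $0<\kappa<N/2$ and $\eta,\vartheta\in C_c^\infty(\mathbb R^N)$, with $\vartheta=1$ near $\operatorname{supp}\eta$. If $w\in L_\kappa$ and $\vartheta w\in H^{\kappa+1}$, then*

$$
\big\|I_\kappa\big(\eta D(-\Delta)^\kappa w\big)-\eta Dw\big\|_\kappa^2+|\mathcal Q^\kappa_\eta(w)|\le C\big(\|\vartheta w\|_\kappa+\|w\|_{L_\kappa}\big)^2 .
$$

*Proof.* Let $X=\eta D$ and $T=[X,(-\Delta)^\kappa]$. The first term is $\|Tw\|_{-\kappa}^2$, and

$$
\mathcal Q^\kappa_\eta(w)=\|Tw\|_{-\kappa}^2+2\langle Xw,Tw\rangle .
$$

The function $T((1-\vartheta)w)$ is supported in $\operatorname{supp}\eta$, and each of its derivatives is bounded by $C\|w\|_{L_\kappa}$. So we may assume that $w$ is supported in a fixed compact set.

On such functions $T$ is locally a pseudodifferential operator of order $2\kappa$ with real principal symbol, and $Tw$ decays like $|x|^{-N-2\kappa}$. Hence $\|Tw\|_{-\kappa}\le C\|w\|_\kappa$. The operator $X^*T$ has order $2\kappa+1$ and purely imaginary principal symbol. Its symmetric part therefore has order $2\kappa$, which bounds $\langle Xw,Tw\rangle$. ∎

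By mollification, $\mathcal Q^\kappa_\eta$ extends continuously to all $w\in L_\kappa$ that belong to $H^\kappa$ near $\operatorname{supp}\eta$. It is unchanged when a constant is added to $w$.

The sharp dimensions come from the next inequality.

**Lemma 3.4.** *Let $\beta>0$, $y\ne0$, and*

$$
\Phi(w)=\frac{(w+\beta)^2}{w(w+2\beta)},\qquad k_j=\frac{(j+\beta)^2}{j+2\beta}=j+\frac{\beta^2}{j+2\beta}.
$$

*On $[0,\infty)$, the function $x\mapsto|\Phi(x+iy)|$ first increases and then decreases to $1$. Moreover,*

$$
|\Phi(x+iy)|^2\le\frac{y^2+k_j^2}{y^2+j^2}\qquad\text{whenever }x\ge j\ge0. \tag{3.1}
$$

*Proof.* With $X=(x+\beta)^2$ we have

$$
|\Phi(x+iy)|^{-2}=1-\beta^2\,\frac{2X-2y^2-\beta^2}{(X+y^2)^2}.
$$

So $|\Phi|^2$ increases until $X=3y^2+\beta^2$ and then decreases to $1$. Its maximum is $1+\beta^2/(4y^2)$. This proves (3.1) for $j=0$.

Let $j>0$. At $x=j$, (3.1) is the Cauchy–Schwarz inequality

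$$
\big((j+\beta)^2+y^2\big)^2\le\big((j+2\beta)^2+y^2\big)(k_j^2+y^2).
$$

If $y^2\le Y:=j(j+2\beta)/3$, then $|\Phi|$ decreases on $[j,\infty)$, and (3.1) follows. For $y^2=Y$ the maximum is at $x=j$, and (3.1) at that point reads $\frac{\beta^2}4(1+j^2/y^2)\le k_j^2-j^2$. This inequality persists for $y^2>Y$. It says exactly that the maximum is at most the right side of (3.1). ∎

## 4. Technical results

Fix $0<\kappa<N/2$ and write $x=e^t\theta$ with $|\theta|=1$. For a function $w$ and a density $h$, expand $|x|^{N/2-\kappa}w$ and $|x|^{N/2+\kappa}h$ in spherical harmonics. Denote the coefficients of one harmonic of degree $\ell$ by $\tilde w(t)$ and $\check h(t)$. It is classical (see [19]) that $h=(-\Delta)^\kappa w$ corresponds to $\check h=M\tilde w$, where $M=M_\ell(\partial_t)$ and

$$
M_\ell(z)=4^\kappa\prod_\pm\frac{\Gamma\big(\frac12(\frac N2+\kappa+\ell\pm z)\big)}{\Gamma\big(\frac12(\frac N2-\kappa+\ell\pm z)\big)} .
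$$

Thus $\|w\|_\kappa^2=\sum\|M^{1/2}\tilde w\|^2$ and $\|h\|_{-\kappa}^2=\sum\|M^{-1/2}\check h\|^2$. The sums run over all harmonics and the norms are those of $L^2(\mathbb R)$. In particular, Hardy's inequality holds with constant $M_0(0)$.

Put $p(z)=z-\frac N2+\kappa$. Then $D$ acts on $\tilde w$ as $p(\partial_t)$, and on $\check h$ as $p(\partial_t)-2\kappa$. For $z=b+i\tau$ with $0\le b\le N/2$, define

$$
\mathsf a_1=e_\ell\,(p(z)-2\kappa)\frac{M_\ell(z)}{M_\ell(i\tau)},\qquad \mathsf a_2=e_\ell\,p(z),\qquad q^\kappa_\ell(b,\tau)=|\mathsf a_1|^2-|\mathsf a_2|^2 .
$$

Here $e_\ell=1$ for $\ell\ge1$, and $e_0=(1+i\tau)/p(z)$. The factor $e_0$ accounts for the invariance under adding constants. It creates no pole, since $M_0$ vanishes at the zero of $p$. Up to normalization, $q^\kappa_\ell(b,\cdot)$ is the symbol of $\mathcal Q^\kappa_\eta$ for $\eta=|x|^{-b}$.

Stirling's formula gives

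$$
|M_\ell^{(j)}(z)|\le C_j(1+\ell+|\tau|)^{2\kappa-j},\qquad M_\ell(i\tau)\ge c\,(1+\ell+|\tau|)^{2\kappa}. \tag{4.1}
$$

Let $S^m$ denote the usual symbols of order $m$ in $\tau$, always with bounds independent of $\ell$. By Taylor's formula, $M_\ell(z)/M_\ell(i\tau)$ equals $1+bM_\ell'(i\tau)/M_\ell(i\tau)$ modulo $S^{-2}$. The second term is purely imaginary and lies in $S^{-1}$. It follows that

$$
\mathsf a_i-i\tau\in S^0,\qquad \operatorname{Im}\mathsf a_i-\tau\in S^{-1},\qquad q^\kappa_\ell\in S^0, \tag{4.2}
$$

and the same holds for all their $b$-derivatives.

**Proposition 4.1.** *Assume $(\mathcal D)$. If $0<b\le\frac N2-\max\{s,\kappa\}$, then $\inf_{\ell,\tau}q^\kappa_\ell(b,\tau)>0$.*

*Proof.* Put $\beta=b/2\le(N-2s)/4$, $l=\ell/2$ and $y=\tau/2\ne0$. For $0\le x_0<x_1$, define

$$
J_{[x_0,x_1]}(y)=\log\Big|\frac{x_1+iy}{x_0+iy}\Big|-\sum_{j\ge0}\log\Big|\frac{\Phi(x_0+l+j+iy)}{\Phi(x_1+l+j+iy)}\Big| .
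$$

This expression is additive in the interval. Since $\prod_{j\ge0}\Phi(w+j)=\Gamma(w)\Gamma(w+2\beta)/\Gamma(w+\beta)^2$, we have

$$
\log|\mathsf a_1/\mathsf a_2|=J_{[x_*,\,x_*+\kappa]}(y),\qquad x_*=\tfrac12\big(\tfrac N2-\kappa-b\big)\ge0 .
$$

**Step 1: the interval $[0,s]$.** We claim that there is $L<s$, independent of $l$ and $y$, such that

$$
\Pi:=\prod_{j\ge0}\Big|\frac{\Phi(l+j+iy)}{\Phi(l+j+s+iy)}\Big|^2\le1+\frac{L^2}{y^2}. \tag{4.3}
$$

If $s<1$, the intervals $[l+j,l+j+s]$ are disjoint. So $\log\Pi$ is at most the total decrease of $\log|\Phi(x+iy)|^2$ on $x\ge0$. By Lemma 3.4, (4.3) holds with $L=\beta/2$. This is less than $s$ because $N<10s$.

If $s\in\mathbb N$, then $\Pi=\prod_{j<s}|\Phi(l+j+iy)|^2$. Define $L_1=k_0$ and $L_{n+1}=\max\{L_n,n\}\,k_n/n$. For $\Lambda\ge n\ge1$ we have

$$
\frac{y^2+k_n^2}{y^2+n^2}\le\frac{y^2+\Lambda^2k_n^2/n^2}{y^2+\Lambda^2}.
$$

Using this with $\Lambda=\max\{L_n,n\}$ and (3.1), induction gives (4.3) with $L=L_s$.

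It remains to check that $L_s<s$. If $L_n\ge n$ for all $n<s$, then

$$
L_s=\frac{k_0k_1\cdots k_{s-1}}{(s-1)!}=s\,\mathcal R(s,\beta)<s .
$$

Otherwise $L_n<n$ for some $n<s$. Since $L_n\ge k_{n-1}$ and $k_j-j$ is decreasing, we get $L_{n+1}=k_n<n+1$. Repeating this gives $L_s<s$.

The claim is proved. It yields

$$
J_{[0,s]}(y)\ge\frac12\log\frac{y^2+s^2}{y^2+L^2}\ge\frac c{1+y^2}. \tag{4.4}
$$

**Step 2: other intervals.** Frullani's formula gives $\log\Phi(w)=\int_0^\infty e^{-wt}(1-e^{-\beta t})^2\,dt/t$. Hence

$$
J_{[x_0,x_1]}(y)=\int_0^\infty\frac{e^{-x_0t}-e^{-x_1t}}t\Big(1-e^{-lt}\frac{(1-e^{-\beta t})^2}{1-e^{-t}}\Big)\cos(yt)\,dt .
$$

For $x_0=0$ this holds as a Fourier transform in $L^2$, by letting $x_0\downarrow0$.

Suppose that the interval has length $d\le s$ and midpoint $m\ge s/2$. Its integrand is that of $[0,s]$ multiplied by

$$
e^{-(m-s/2)|t|}\,\frac{\sinh(dt/2)}{\sinh(st/2)} .
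$$

Both factors are Fourier transforms of finite positive measures. Indeed, for $d<s$ the transform of the second is a positive multiple of $\big(\cosh(2\pi y/s)+\cos(\pi d/s)\big)^{-1}$. So $J_{[x_0,x_1]}$ is the convolution of $J_{[0,s]}$ with a nonzero positive measure independent of $\ell$. It therefore also satisfies a lower bound $c/(1+y^2)$.

If $\kappa\le s$, the interval $[x_*,x_*+\kappa]$ is of this type, because its midpoint is $N/4-b/2\ge s/2$. If $\kappa>s$, we cut it into $[x_*,x_*+s]$ and further pieces of length at most $s$, all of this type. In both cases $\log|\mathsf a_1/\mathsf a_2|\ge c/(1+\tau^2)$.

**Step 3.** Since $b\le N/2-\kappa$, the symbol $\mathsf a_1$ has no zeros. By (4.1), $|\mathsf a_1|^2\ge c(1+\tau^2)$ uniformly in $\ell$. Thus $q^\kappa_\ell=|\mathsf a_1|^2(1-|\mathsf a_2/\mathsf a_1|^2)\ge c$ for $\tau\neq0$, and for $\tau=0$ by continuity. ∎

We need weights whose exponent changes between $0$ and $\infty$. Let $0<b_0<b_1<N/2$. Fix a smooth function $\mathsf b:\mathbb R\to[b_0,b_1]$ equal to $b_0$ on $(-\infty,0]$ and to $b_1$ on $[1,\infty)$. For small $\varepsilon>0$, with $t=\log|x|$, put

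$$
b(t)=\mathsf b(\varepsilon t),\qquad\eta=\exp\Big(-\int_0^tb\Big),\qquad\zeta_k=\zeta(t/k),\qquad\chi=\chi_0(\varepsilon t).
$$

Here $\zeta\in C_c^\infty(\mathbb R)$ and $\zeta(0)=1$. The smooth function $\chi_0$ vanishes on $(-\infty,-3]$ and equals $1$ on $[-2,\infty)$.

**Lemma 4.2.** *Suppose that $\inf_{\ell,\tau}q^\kappa_\ell(b_0,\tau)>0$, and let $\varepsilon$ be small enough. Suppose that $\eta\,(w-w_0)\in\dot H^\kappa$ for some constant $w_0$, and that $\nu=(-\Delta)^\kappa w\ge0$. Then*

$$
\lim_{k\to\infty}\mathcal Q^\kappa_{\zeta_k\eta}(w)\ge c\sup_{0<r\le1}\Big(r^{\kappa-\frac N2-b_0}\,\nu(B_r\setminus B_{r/2})\Big)^2-C\|\chi\eta w\|_\kappa^2 ,
$$

*where $c,C>0$ do not depend on $w$ or $w_0$. The last term can be omitted if $q^\kappa_\ell(b,\tau)$ has a positive lower bound for all $b\in[b_0,b_1]$.*

*Proof.* We work with one harmonic at a time. For $\ell\ge1$ put $K=M^{1/2}$ and $P=1$. For $\ell=0$ put $K=(1+\partial_t)^{-1}M^{1/2}$ and $P=p$. Let

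$$
v=K\eta P(\partial_t)\tilde w .
$$

Adding a constant to $w$ does not change $v$, and $\sum\|v\|^2\le C\|\eta(w-w_0)\|_\kappa^2$. Define

$$
A_1=M^{-1/2}\eta\,\frac{(p-2\kappa)M_\ell}{P}(\partial_t)\,\eta^{-1}K^{-1},\qquad A_2=M^{1/2}\eta\,\frac pP(\partial_t)\,\eta^{-1}K^{-1},
$$

and $Z_k=M^{1/2}\zeta_kM^{-1/2}$. For $w\in C_c^\infty(\mathbb R^N\setminus\{0\})$, (2.3) becomes

$$
\mathcal Q^\kappa_{\zeta_k\eta}(w)=\sum\big(\|Z_k^*A_1v\|^2-\|Z_kA_2v\|^2\big). \tag{4.5}
$$

We use the pseudodifferential calculus on $\mathbb R$ [10, Chapter 18]. Its constants are independent of $\ell$, by (4.1) and because the weights $1+\ell+|\tau|$ are uniformly temperate. We write $\varepsilon\Psi^m$ for an operator whose symbol is $O(\varepsilon)$ in $S^m$. An operator in $\varepsilon\Psi^0$ has norm $O(\varepsilon)$ on $L^2$.

*Conjugation by the weight.* Let $T$ be one of the functions $(p-2\kappa)M_\ell/P$ and $p/P$, which are holomorphic for $0\le\operatorname{Re}z\le N/2$. Let $\bar b(t,t')$ be the mean of $b$ between $t'$ and $t$. Then $\eta(t)/\eta(t')=e^{-\bar b\,(t-t')}$. Shifting the contour shows that $\eta T(\partial_t)\eta^{-1}$ has amplitude $T(\bar b(t,t')+i\tau)$.

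Differentiating this amplitude in $t$ or $t'$ gains a factor $\varepsilon$ and one order. Each remainder in the calculus contains one such derivative and one $\tau$-derivative. Hence

$$
A_i=\operatorname{Op}\big(\mathsf a_i(b(t),\tau)\big)+\varepsilon\Psi^{-1}.
$$

By (4.2), the $t$-derivatives of these symbols are $O(\varepsilon)$ in $S^0$. Therefore

$$
\mathcal A:=A_1^*A_1-A_2^*A_2=\operatorname{Op}\big(q^\kappa_\ell(b(t),\tau)\big)+\varepsilon\Psi^0 . \tag{4.6}
$$

In particular, $\mathcal A$ is bounded on $L^2$, uniformly in $\ell$.

*Removing the cutoff.* The symbol of $Z_k$ is $\zeta_k-\frac i2\zeta_k'\,\partial_\tau\log M_\ell(i\tau)$ modulo $k^{-1}S^{-2}$. So $Z_k^*Z_k$ and $Z_kZ_k^*$ both equal $\zeta_k^2+k^{-1}\Psi^{-2}$. Since $A_i-\partial_t$ has order zero, we also have, for $i=1,2$,

$$
[A_i^*,\zeta_k^2]A_i=-(\zeta_k^2)'\partial_t+k^{-1}\Psi^0 .
$$

The first-order terms cancel in the difference, and (4.5) takes the form

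$$
\mathcal Q^\kappa_{\zeta_k\eta}(w)=\sum\big\langle(\zeta_k^2\mathcal A+k^{-1}\Psi^0)v,v\big\rangle .
$$

By Hardy's inequality and $b_1<N/2$, the norm $\|\eta w\|_\kappa$ controls $\|w\|_{L_\kappa}$. So this identity extends to our $w$ by density and Lemma 3.3. Letting $k\to\infty$, we obtain

$$
\lim_{k\to\infty}\mathcal Q^\kappa_{\zeta_k\eta}(w)=\sum\langle\mathcal Av,v\rangle .
$$

*The lower bound.* Let $\chi_1=\chi_0(\varepsilon t-2)$. Then $\chi_1=1$ for $t\ge0$, and $\chi=1$ near $\operatorname{supp}\chi_1$. There are $c_0>0$ and $C_0\ge0$ such that

$$
q^\kappa_\ell(b(t),\tau)+C_0\chi_1^2\ge2c_0 .
$$

Under the stronger hypothesis we take $C_0=0$. The symbol $\mathsf r=(q^\kappa_\ell+C_0\chi_1^2-c_0)^{1/2}$ lies in $S^0$, and its $t$-derivatives are $O(\varepsilon)$. From $\operatorname{Op}(\mathsf r)^*\operatorname{Op}(\mathsf r)\ge0$ and (4.6) we get

$$
\langle\mathcal Av,v\rangle\ge(c_0-C\varepsilon)\|v\|^2-C_0\|\chi_1v\|^2 .
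$$

Next, $\|\chi_1v-K\chi_1K^{-1}v\|\le C\varepsilon\|v\|$. Since $P(\partial_t)$ is local,

$$
\|K\chi_1K^{-1}v\|=\|K\chi_1P(\partial_t+b(t))(\chi\eta\tilde w)\|\le C\|M^{1/2}\chi\eta\tilde w\| .
$$

For small $\varepsilon$ we conclude that

$$
\sum\langle\mathcal Av,v\rangle\ge\frac{c_0}2\sum\|v\|^2-CC_0\|\chi\eta w\|_\kappa^2 .
$$

Finally, for $\ell=0$ we have $\eta\check\nu=\eta\,(M_0/p)(\partial_t)\,\eta^{-1}K^{-1}v$. This operator has order $\kappa$, so $\|\eta\check\nu\|_{H^{-\kappa}(\mathbb R)}\le C\|v\|$. Test with translates of a fixed nonnegative bump. Since $\nu\ge0$, this gives $r^{\kappa-N/2-b_0}\nu(B_r\setminus B_{r/2})\le C\|v\|$ for $r\le1$. ∎

**Choice of $\gamma$.** Assume $(\mathcal D)$ and put $b_*=\min\{a,\mu/2\}$. By (4.2), $q^\kappa_\ell$ is Lipschitz in $b$, uniformly in $\ell$ and $\tau$. By Proposition 4.1 we can therefore fix $0<\gamma<\frac12\min\{s,1\}$ such that:

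- $q^s_\ell$ has a positive lower bound for $b\in[b_*,a+2\gamma]$;
- $q^\sigma_\ell$ has a positive lower bound for $b\in[b_*,b_*+2\gamma]$;
- $\gamma<s-\sigma$ if $\sigma<s$.

**Proposition 4.3.** *Let $[u]_{C^\gamma(\mathbb R^N)}<\infty$ and $\rho=(-\Delta)^su\ge0$ in $\mathbb R^N$. Let $V=I_\sigma G$, where $G\ge0$ satisfies*

$$
\int\frac{G(y)\,dy}{(1+|y|)^\mu}<\infty,\qquad\|G1_{B_r(x_0)}\|_{-\sigma}\le Cr^{a+\gamma}\quad\text{for all }x_0\text{ and }r. \tag{4.7}
$$

*Suppose that every translate of the pair $(u,V)$ satisfies*

$$
\mathcal Q^s_\eta(u)+\mathcal Q^\sigma_\eta(V)\le0\qquad\text{for all }\eta\in C_c^\infty(\mathbb R^N). \tag{4.8}
$$

*Then $u$ is constant.*

*Proof.* We use Lemma 4.2 for $\kappa=s$ and $\kappa=\sigma$, with the same $\varepsilon$ and

$$
b_0=b_*+\gamma/2,\qquad b_1=a+2\gamma .
$$

Put $\delta=\sigma-s+\gamma$, so that $a+\gamma=\mu/2+\delta$. By (2.1) and (4.7), $\int_{B_r(x_0)}G\le Cr^{\mu+\delta}$.

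**Step 1: the weighted norms are finite.** Let $\varphi_r=\varphi(\cdot/r)$, $r\in2^{\mathbb Z}$, be a dyadic partition of unity with $\varphi$ supported in $B_1\setminus B_{1/4}$. Lemma 3.2, rescaled, gives $\|\varphi_r(u-u(0))\|_s\le Cr^{a+\gamma}$. Since $b_0<a+\gamma<b_1$, we get $\eta(u-u(0))\in\dot H^s$.

Put $V^r=I_\sigma(G1_{\mathbb R^N\setminus B_{2r}})$. On $B_r$ we have $|\nabla^jV^r|\le C_j\int_{|y|>2r}G|y|^{-\mu-j}dy$. Hence

$$
\|\varphi_rV\|_\sigma\le C\|G1_{B_{2r}}\|_{-\sigma}+Cr^{\mu/2}V^r(0). \tag{4.9}
$$

If $\sigma<s$, then $\delta<0$ and $V^r(0)\le Cr^\delta$. So $\|\varphi_rV\|_\sigma\le Cr^{a+\gamma}$, and $\eta V\in\dot H^\sigma$.

If $\sigma\ge s$, then $\delta\ge\gamma$ and $V(0)<\infty$. For $r\le1$ we have $V(0)-V^r(0)\le Cr^\gamma$, and $r^j|\nabla^jV^r|\le C_jr^\gamma$ on $B_r$ for $j\ge1$. So $\|\varphi_r(V-V(0))\|_\sigma$ is $O(r^{\mu/2+\gamma})$ for $r\le1$. By (4.9) it is $O(r^{a+\gamma})$ for $r\ge1$. Thus $\eta(V-V(0))\in\dot H^\sigma$.

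The same holds for all translates and dilates of the pair.

**Step 2: the case $\sigma\le s$.** Here $b_*=a$, and Lemma 4.2 applies to both $u$ and $V$ without its last term. By (4.8), $\rho=0$ on $B_1\setminus\{0\}$. Translating, we get $\rho=0$.

**Step 3: the case $\sigma>s$.** Here $b_0=(\mu+\gamma)/2$, and the last term in Lemma 4.2 remains for $V$. We control it by iteration. Suppose that, for some $0<\theta\le\delta$,

$$
\|G1_{B_R}\|_{-\sigma}\le CR^{\mu/2+\theta}\qquad\text{for all }R\ge1. \tag{4.10}
$$

By (4.7), this holds for $\theta=\delta$.

Let $x_0\in\mathbb R^N$ and $R\ge1+|x_0|$. The pair $u_R=R^au(x_0+R\,\cdot)$, $V_R=R^{\mu/2}V(x_0+R\,\cdot)$ satisfies (4.8). Apply (4.9) with centre $x_0$ on the scales $r\ge cR$ that meet the support of $\chi((\cdot-x_0)/R)$. On these scales $\int_{|y-x_0|>2r}G|y-x_0|^{-\mu}dy\le C$, by the first condition in (4.7). Since $b_1>\mu/2+\theta$, summing over $r$ gives

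$$
\|\chi\eta V_R\|_\sigma\le CR^{\mu/2+\theta},
$$

with $C$ independent of $x_0$ and $R$.

Let $E_r=B_r(x_0)\setminus B_{r/2}(x_0)$. Lemma 4.2 and (4.8) now yield

$$
r^{-a}\rho(E_r)+r^{-\mu/2}\int_{E_r}G\le C\Big(\frac rR\Big)^{(\mu+\gamma)/2}R^{\mu/2+\theta}\qquad(r\le R). \tag{4.11}
$$

In particular, $r^{-\mu}\int_{E_r}G\le C(r/R)^{\gamma/2}R^\theta$. Summing over dyadic $r\le R=1+|x_0|$ gives $V(x_0)\le C(1+|x_0|)^\theta$. Therefore, for $R\ge1$,

$$
\|G1_{B_R}\|_{-\sigma}^2\le\sup_{B_R}V\int_{B_R}G\le CR^{\theta+\mu}.
$$

This is (4.10) with $\theta/2$ in place of $\theta$. After finitely many steps we have $\theta<\gamma/2$. Letting $R\to\infty$ in (4.11) then gives $\rho=0$.

In both cases $u$ is $s$-harmonic in $\mathbb R^N$. The interior estimate gives $|\nabla u|\le CR^{\gamma-1}$ for every $R$, so $u$ is constant. ∎

## 5. Proof of Theorems 2.2 and 2.3

**Proof of Theorem 2.2.** For $x\in B_{3/4}$ put $d_x=3/4-|x|$, and define

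$$
\mathcal N(u)=\sup_{x\ne y\in B_{3/4}}\min\{d_x,d_y\}^{N+\gamma}\,\frac{|u(x)-u(y)|}{|x-y|^\gamma}.
$$

This is finite because $u\in C^1(B_1)$. Averaging over $B_{\epsilon d_x}(x)$ gives

$$
d_x^N|u(x)|\le C\epsilon^\gamma\mathcal N(u)+C\epsilon^{-N}\|u\|_{L_s}\qquad(0<\epsilon\le1/2). \tag{5.1}
$$

So it suffices to prove $\mathcal N(u)\le C\|u\|_{L_s}$. Suppose instead that there are stable solutions $u_n$, each with its own domain and nonlinearities, such that $\mathcal N_n:=\mathcal N(u_n)>n\|u_n\|_{L_s}$.

**Step 1: blow-up.** Choose $x_n,y_n$ attaining at least half of the supremum, with $d_n:=d_{x_n}\le d_{y_n}$. Put $r_n=|x_n-y_n|$. By (5.1), $\sup d_x^N|u_n(x)|=o(\mathcal N_n)$. This forces $R_n:=d_n/(8r_n)\to\infty$.

Let $A_n=\mathcal N_nd_n^{-N-\gamma}r_n^\gamma$ and $c_n=u_n(x_n)$. Replace $u_n$, $g$ and $F$ by

$$
\frac{u_n(x_n+r_n\,\cdot)-c_n}{A_n},\qquad\frac{r_n^{2s}}{A_n}\,g(c_n+A_n\,\cdot),\qquad\frac{r_n^{s+\sigma}}{A_n}\,F(c_n+A_n\,\cdot).
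$$

This preserves $(P)$, $(\mathcal M)$ and stability. The new solutions, still called $u_n$, have domains $\Omega_n\supset B_{8R_n}$ and satisfy

$$
u_n(0)=0,\quad\operatorname*{osc}_{\overline B_1}u_n\ge\frac12,\quad[u_n]_{C^\gamma(B_{4R_n})}\le2^{N+\gamma},\quad\int_{|x|>4R_n}\frac{|u_n|\,dx}{|x|^{N+2s}}\le CR_n^{\gamma-2s}.
$$

We write $f_n$ and $F_n$ for the new nonlinearities evaluated at $u_n(x)$, and $V_n,\rho_n,W_n$ for the associated quantities.

By Lemma 3.2, a subsequence converges locally uniformly, in $L_s$ and in $H^s_{\rm loc}$. The limit $u$ is nonconstant, with $[u]_{C^\gamma(\mathbb R^N)}<\infty$ and $(-\Delta)^su\ge0$. The same lemma gives, for each fixed ball $B$ and large $n$,

$$
\int_B\rho_n+\|1_B\rho_n\|_{-s}\le C_B . \tag{5.2}
$$

**Step 2: the nonlocal term.** Let $B\subset B_{2R_n}$ be a ball of radius $r$. Testing (2.2) with a cutoff and using (2.1), we get

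$$
\|f_n1_B\|_{-\sigma}\le Cr^a,\qquad\int_Bf_n\le Cr^{N-s-\sigma}. \tag{5.3}
$$

Put $m_n(B)=\inf_BF_n$. Since $F$ is convex and nondecreasing,

$$
0\le F_n-m_n(B)\le Cr^\gamma f_n\quad\text{on }B. \tag{5.4}
$$

Suppose that $B\subset B'\subset B_{2R_n}$, where $B'$ has radius at most $4r$. Averaging (5.4) for $B'$ over $B$ gives $m_n(B)-m_n(B')\le Cr^{\gamma-s-\sigma}$. Put $m_n=m_n(B_{2R_n})$. Summing over doubling radii, we get $m_n(B)-m_n\le Cr^{\gamma-s-\sigma}$ for $B\subset B_{R_n}$. So the function $G_n=F_n-m_n$ is nonnegative on $B_{2R_n}$, and

$$
\|G_n1_B\|_{-\sigma}\le Cr^{a+\gamma}\qquad(B\subset B_{R_n}). \tag{5.5}
$$

We claim that, for a fixed ball $B$, the sequence $G_n1_B$ is relatively compact in $L^1\cap\dot H^{-\sigma}$. Given $\epsilon>0$, let $t_n=\max\{\sup_Bu_n-\epsilon,\ \inf_Bu_n\}$. By equicontinuity, $u_n\ge t_n$ on a subset of $B$ of measure at least $c_\epsilon$. By (5.3) and monotonicity, the $n$-th nonlinearity $f$ is at most $C_\epsilon$ below $t_n$.

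Replacing $u_n$ by $\min\{u_n,t_n\}$ in the definition of $G_n$ therefore produces a sequence bounded in $C^\gamma(B)$. This replacement changes $G_n$ by at most $\epsilon f_n$, which is $O(\epsilon)$ in both norms. The claim follows.

Along a subsequence, then, $G_n1_B\to G1_B$ in both norms for every ball $B$. By (5.5), $G$ satisfies the second condition in (4.7).

Suppose that the first condition fails. Then $\inf_BV_n\to\infty$ for every $B$. Since $V_nf_n\le\rho_n$, (5.2) gives $\int_Bf_n\to0$. By (5.4), $G$ is constant. Since $\int_{B_r}G\le Cr^{N-s-\sigma+\gamma}$, this constant is $0$, which is a contradiction. Thus (4.7) holds. Put $V=I_\sigma G$.

**Step 3: the limit inequality.** We prove (4.8); the proof for translates is identical. Fix $\eta\in C_c^\infty$, a ball $B\supset\operatorname{supp}\eta$, and a large $R$ with $B\subset B_{R/2}$. Constants below may depend on $\eta$ and $B$, but not on $R$ or $n$. For large $n$, split $V_n=V_n'+V_n''$, where

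$$
V_n'=I_\sigma(G_n1_{B_R}),\qquad V_n''=I_\sigma\big(m_n1_{B_R}+F_n1_{\Omega_n\setminus B_R}\big).
$$

Both parts are nonnegative. On $B$ we have

$$
|\nabla V_n''|+|\nabla^2V_n''|\le\frac CRV_n'',\qquad f_nV_n''\le\rho_n . \tag{5.6}
$$

Let $\phi=\eta Du_n$, $\psi=\e ta DV_n'$ be understood as $\phi=\eta\,Du_n$ and $\psi=\eta\,DV_n'$. Differentiating the equation gives

$$
h:=W_n\phi+f_n\psi=\eta D\rho_n-\eta f_nDV_n'',\qquad k:=f_n\phi=\eta DF_n=\eta D(-\Delta)^\sigma V_n' .
$$

Apply Lemma 3.1 with $\psi'=I_\sigma k$ and $\phi'=\vartheta(\cdot/R_n)I_sh$, where $\vartheta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. By (5.2) and (5.6), $h$ is bounded as a distribution of order one with support in $B$. So $|\nabla^jI_sh|\le C_j|x|^{2s-N-j}$ for large $|x|$, and $\|\phi'-I_sh\|_s\le CR_n^{-a}$. Since $2\int\phi'h-\|\phi'\|_s^2=\|h\|_{-s}^2-\|\phi'-I_sh\|_s^2$, we obtain

$$
\|h\|_{-s}^2+\|k\|_{-\sigma}^2\le\|\eta Du_n\|_s^2+\|\eta DV_n'\|_\sigma^2+o(1). \tag{5.7}
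$$

We now remove the term containing $V_n''$. By Lemma 3.3, $I_s(\eta D\rho_n)=\eta Du_n+z_n$ with $\|z_n\|_s\le C$. Hence

$$
\|h\|_{-s}^2\ge\|\eta D\rho_n\|_{-s}^2-2\int\eta^2\,DV_n''\,DF_n-C\|\eta f_nDV_n''\|_{-s}.
$$

By (2.1), (5.2) and (5.6), the last norm is at most $C/R$. In the integral we replace $F_n$ by $F_n-m_n(B)$ and integrate by parts. By (5.4) and (5.6), the integral is at most $\frac CR\int_BV_n''f_n\le C/R$ in absolute value. So (5.7) becomes

$$
\mathcal Q^s_\eta(u_n)+\mathcal Q^\sigma_\eta(V_n')\le\frac CR+o(1).
$$

As $n\to\infty$, $V_n'\to I_\sigma(G1_{B_R})$ in $\dot H^\sigma$. As $R\to\infty$, $I_\sigma(G1_{B_R})\to V$ in $H^\sigma_{\rm loc}\cap L_\sigma$, by (4.7). Lemma 3.3 allows us to take both limits, and (4.8) follows.

By Proposition 4.3, $u$ is constant. This contradicts Step 1. ∎

**Proof of Theorem 2.3.** The function $u_*=-2s\log|x|$ solves $(-\Delta)^su_*=c_*e^{u_*}=c_*|x|^{-2s}$, where $c_*=4^s\,\Gamma(1+s)\Gamma(N/2)/\Gamma(N/2-s)$. The ratio of the Hardy constant to $c_*$ is $\mathcal R(s,\frac{N-2s}4)$. So the hypothesis gives

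$$
c_*\int|x|^{-2s}\phi^2\le\|\phi\|_s^2\qquad(\phi\in\dot H^s). \tag{5.8}
$$

Let $H=u_*-I_s(1_{B_1}c_*e^{u_*})$, which is $s$-harmonic in $B_1$, and let $g_n(t)=c_*ne^t/(n+e^t)$. Monotone iteration starting from $H$ gives solutions of

$$
u_n=H+I_s\big(1_{B_1}g_n(u_n)\big),\qquad H\le u_n\le u_{n+1}\le u_* .
$$

They are continuous in $B_1$ and bounded in $L_s$. They are stable by (5.8), because $g_n'(u_n)\le c_*e^{u_*}$.

Put $w=u_*-\lim u_n\ge0$. Then $w=I_s\big(1_{B_1}c_*|x|^{-2s}(1-e^{-w})\big)$, so $w\in\dot H^s$. If $w\ne0$, then

$$
\|w\|_s^2=c_*\int_{B_1}|x|^{-2s}(1-e^{-w})\,w<c_*\int|x|^{-2s}w^2,
$$

contrary to (5.8). Hence $u_n\uparrow u_*$, which is unbounded near $0$. ∎

## 6. Applications

**Proof of Theorem 2.5.** Let $\mathcal G$ be the Green operator of the boundary value problem. For $s\in\mathbb N$ it is the $s$-th power of the Green operator of the Dirichlet Laplacian. Let $\varphi_1>0$ be the first eigenfunction, with eigenvalue $\lambda_1$.

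The operator $\mathcal G$ is compact and positive on $L^2(\Omega)$, preserves order, and improves integrability. If $0\le h\in L^\infty$ and $h\ne0$, then $c\varphi_1\le\mathcal Gh\le C\varphi_1$. This is Hopf's lemma together with the boundary estimate, for which see [14] when $s<1$. Functions on $\Omega$ are extended by zero.

Write $\rho[w]=g(w)+I_\sigma(1_\Omega F(w))f(w)$ and $\mathcal T(w)=\lambda\mathcal G\rho[w]$. The map $\mathcal T$ is order preserving. Whenever a bounded nonnegative supersolution exists, the iterates $\mathcal T^k(0)$ increase to the minimal solution $u_\lambda$. The constant $1$ is a supersolution for small $\lambda$. So the admissible $\lambda$ form an interval with endpoints $0$ and $\lambda^*>0$, and $u_\lambda$ increases with $\lambda$. Fix an admissible $\lambda_0$, let $\lambda\ge\lambda_0$ be admissible, and put $u=u_\lambda$.

**Step 1: an $L^1$ bound.** We have $V\ge c\int_\Omega F(u)$ in $\Omega$. Under the second alternative, $F$ is superlinear and $f\ge f(0)>0$. So under either alternative, for every $K$,

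$$
\int\rho[u]\varphi_1\ge K\int u\varphi_1-C_K .
$$

Since $\lambda_1\int u\varphi_1=\lambda\int\rho[u]\varphi_1$, it follows that $\lambda\int\rho[u]\varphi_1\le C$. Hence $\|u\|_{L^1}=\lambda\int\rho[u]\,\mathcal G1\le C$. Also $\rho[u]\ge\rho[0]\ge c>0$, which shows that $\lambda^*<\infty$.

**Step 2: stability.** The derivative of $\mathcal T$ at $u$ is $\mathcal K=\lambda\mathcal G\mathcal W$, where $\mathcal W\phi=W\phi+f(u)I_\sigma(1_\Omega f(u)\phi)$.

Suppose that $u$ is unstable. Then $\lambda\mathcal G^{1/2}\mathcal W\mathcal G^{1/2}$ has an eigenvalue $r>1$. So $\mathcal K$ has the same eigenvalue, with a bounded eigenfunction $\phi$. The function $\phi_1=\mathcal K|\phi|$ satisfies $\mathcal K\phi_1\ge r\phi_1$, and both $\phi_1$ and $u$ are comparable to $\varphi_1$. For small $\epsilon>0$ we therefore have $u-\epsilon\phi_1\ge0$ and

$$
\mathcal T(u-\epsilon\phi_1)\le u-\epsilon r\phi_1+o(\epsilon)\varphi_1\le u-\epsilon\phi_1 .
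$$

This contradicts minimality. So $u$ is a stable solution of $(P)$ with nonlinearities $\lambda g$ and $\sqrt\lambda F$. By Theorem 2.2 and Step 1, $u$ is bounded on each compact subset of $\Omega$, uniformly in $\lambda$.

**Step 3: a bound near the boundary.** We follow the idea of [7]. The domain $\Omega$ is a union of balls of some radius $r_0$. For a unit vector $e$ and $0<\delta\le r_0$, let

$$
\Sigma=\Big\{x:\ x\cdot e>\sup_{y\in\Omega}y\cdot e-\delta\Big\},
$$

and let $x'$ be the reflection of $x$ in $\partial\Sigma$. None of the balls has its centre in $\Sigma$. So $x\in\Omega\cap\Sigma$ implies $x'\in\Omega$.

Consider the property that $0\le w(x)\le w(x')$ for all $x\in\Sigma$. It is preserved by sums, by products, by $I_\sigma$, and by the maps $w\mapsto1_\Omega\,g(w)$, $1_\Omega\,f(w)$, $1_\Omega\,F(w)$. It is preserved by $\mathcal G$ as well, by the maximum principle for antisymmetric functions, applied $s$ times if $s\in\mathbb N$. So every iterate $\mathcal T^k(0)$ has this property, and so does $u$.

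Let $\operatorname{dist}(x,\partial\Omega)<r_0/4$, and let $\mathbf n$ be the outer normal at a nearest boundary point. If $|e-\mathbf n|<r_0/(4\operatorname{diam}\Omega)$, convexity gives $\sup_{y\in\Omega}(y-x)\cdot e<r_0/2$. Hence $u(x)\le u(x-te)$ for $0<t<r_0$. Averaging over this cone gives $u(x)\le C\|u\|_{L^1}\le C$.

Thus the $u_\lambda$ are uniformly bounded. Their increasing limit $u^*$ is a bounded solution of $(P_{\lambda^*})$. ∎

By Remark 2.4, the proof also covers $N\le2s$ when $F=0$ and $s\in\mathbb N$. We record the two main special cases.

**Corollary 6.1.** *Let $\Omega$ be smooth, bounded and convex.*

1. *If $N\le12$, the extremal solution of $\Delta^2u=\lambda g(u)$ with Navier conditions is bounded for every positive, nondecreasing, superlinear $g\in C^1[0,\infty)$.*
2. *If $3\le N\le9$ and $0<\mu<N$, the extremal solution of $-\Delta u=\lambda\,(|x|^{-\mu}*1_\Omega F(u))\,F'(u)$ with $u=0$ on $\partial\Omega$ is bounded for every convex superlinear $F\in C^2[0,\infty)$ with $F(0)>0$ and $F'(0)>0$.*
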